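\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Degenerate embedded minimal surfaces]{Degenerate embedded minimal surfaces\\ of finite total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Minimal surfaces, finite total curvature, moduli space, Jacobi fields}
\subjclass[2020]{Primary 53A10}

\begin{abstract}
P\'erez and Ros proved that the moduli space of complete embedded minimal
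surfaces of finite total curvature in $\R^3$ is a manifold near every
non-degenerate surface. We show that both the hypothesis and the conclusion
can fail. For every $r\ge4$ we construct embedded surfaces with $r$ ends that
carry $2(r-3)$ independent square integrable Jacobi fields not induced by
rigid motions, and at which the moduli space is not a topological manifold.
With four ends, singular points occur in every even genus at least eight.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with families of complete embedded minimal surfaces of finite
total curvature in $\R^3$ that cross each other in the moduli space.

The ends of such a surface are asymptotic to parallel planes and
half-catenoids, which we take to be horizontal; see~\cite{HK}. For $r\ge3$,
let $\cM(g,r)$ be the space of these surfaces with genus $g$ and $r$ ends, up
to translations. Its topology is that of convergence of the Weierstrass data,
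spelled out in Section~\ref{sec:surfaces}. A \emph{Jacobi field} is a solution
of $\Delta u+|A|^2u=0$. Horizontal translations and rotations about a vertical
axis induce Jacobi fields that tend to zero at every end. A surface is
\emph{non-degenerate} if all Jacobi fields with this decay arise in this way.

P\'erez and Ros~\cite{PR} proved that $\cM(g,r)$ is a real analytic manifold of
dimension $r$ near a non-degenerate surface; see also~\cite{MP}. They also
proved that a symmetry of such a surface that fixes the ends is inherited by
all nearby surfaces. The Costa--Hoffman--Meeks surfaces are non-degenerate, by
work of Nayatani~\cite{Na} for $g\le37$ and of Morabito~\cite{Mo} in general.
To our knowledge, it has remained open whether every embedded surface is
non-degenerate, and whether $\cM(g,r)$ is always a manifold.

We answer both questions in the negative, and show that the degeneracy can be
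arbitrarily large.

\begin{theorem}\label{thm:main}
Let $r\ge4$, let $m$ be a sufficiently large integer, and put $g=(r-2)(m-1)$.
There is a surface $\Sigma\in\cM(g,r)$, invariant under a rotation of order $m$
about a vertical axis, with the following properties.
\begin{enumerate}
\item It carries a $2(r-3)$-dimensional space of Jacobi fields that are
  $O(|x|^{-2})$ at infinity. No non-zero element of this space is induced by a
  Killing field.
\item It is a limit of surfaces in $\cM(g,r)$ without such a rotational
  symmetry.
\item No neighborhood of $\Sigma$ in $\cM(g,r)$ is a topological manifold.
\end{enumerate}
\end{theorem}

For four ends we can specify the genus and identify a singularity.

\begin{theorem}\label{thm:four}
For every $m\ge5$, the space $\cM(2m-2,4)$ contains a degenerate surface
$\Sigma$ with a rotational symmetry of order $m$ and with properties (2) and
(3). If $m$ is even, a neighborhood of $\Sigma$ is homeomorphic to a
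neighborhood of the origin in $\{y\in\R^5 : y_1y_2=0\}$.
\end{theorem}

\medskip

Let us explain where these surfaces come from.

Traizet~\cite{Tr02} constructed minimal surfaces that look like $r$ horizontal
planes joined by $N$ small catenoidal necks. Their genus is $g=N-r+1$. Let
$I_k$ be the set of necks between the planes $k$ and $k+1$. We call it the
$k$-th \emph{level}, and assume that $n_k=|I_k|\ge1$. For $i\ne i'$, put
$\chi_{ii'}=2$ if the two necks are on the same level, $\chi_{ii'}=-1$ if they
are on adjacent levels, and $\chi_{ii'}=0$ otherwise. A \emph{configuration}
consists of positions $p\in\C^N$, with $p_i\ne p_{i'}$ whenever
$\chi_{ii'}\ne0$, and of positive weights $w_1,\dots,w_{r-1}$. We put
$w_0=w_r=0$. The neck $i\in I_k$ has size $c_i=w_k/n_k$. Define
\[
  U(p,q)=\sum_{i<i'}\chi_{ii'}\,q_iq_{i'}\log|p_i-p_{i'}|,\qquad q\in\R^N .
\]
The configuration is \emph{balanced} if $\nabla_pU(p,c)=0$. Traizet's theorem
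applies to balanced configurations at which the Hessian in $p$ has no kernel
beyond the similarities of $\C$. It gives embedded surfaces when $w$ is
\emph{strictly concave}, that is, $2w_k>w_{k-1}+w_{k+1}$ for $1\le k\le r-1$.

Our guide is the work of Chen and Weber~\cite{CW} on triply periodic minimal
surfaces. They observed that a symmetric locus of balanced configurations is
crossed by a second locus at a degenerate configuration. They then found a
corresponding crossing of minimal surfaces by dividing the period condition by
the factor that vanishes on the symmetric family. Other bifurcations of triply
periodic surfaces were obtained in~\cite{KPS}.

We apply this idea to Traizet's dihedral configurations, which have one central
neck and $r-2$ concentric rings of $m$ necks. For $r=4$, with neck sizes $1$
and $x$ on the two rings, the $j$-th Fourier mode of the Hessian degenerates
when
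\[
  j(m-j)=(m-1)\big(m-(m-1)x\big)(1-x+x^2),
\]
and this happens inside the embedded range. The program of probing $\cM(g,r)$
through balanced configurations is due to Traizet~\cite{Tr08}. As far as we
recall, his partly numerical study already considers bifurcations of
configurations, and we claim no priority for that phenomenon.

The difficulty is that a degenerate configuration need not produce a degenerate
surface. Since $U$ is pluriharmonic in $p$, the eigenvalues of its Hessian come
in pairs $\pm b$. Such a pair can avoid zero after an arbitrarily small
perturbation, and no change of index prevents this. We therefore compute the
next term. Let $\Pi$ be the orthogonal projection of $\R^N$ onto the space
$\cZ$ of vectors whose sum over each level is zero, and put
\[
  V(p,c)=|\Pi\nabla_qU(p,c)|^2 .
\]
For necks of size about $t$, the first correction to $U$ turns out to be
$V/(4|\log t|)$. Its sign forces the eigenvalues to cross zero one after the
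other.

\medskip

The plan is the following.

In Section~\ref{sec:energy} we map a family of Riemann surfaces harmonically
into $\R^3$ and reduce the energy to a function of the configuration. Treating
the energy as a function of the conformal structure is classical. For its
second variation, see~\cite{EM,ES}.

In Section~\ref{sec:surfaces} we show that the critical points of this function
describe open subsets of $\cM(g,r)$, and that its Hessian detects Jacobi
fields. No non-degeneracy is assumed.

Section~\ref{sec:rings} exhibits ring configurations that are degenerate in
several Fourier modes at once.

In Section~\ref{sec:crossing} we follow these modes to $t>0$, divide out the
symmetric solutions, and prove both theorems.

\section{Harmonic Maps and the Reduced Energy}\label{sec:energy}

This section and the next are devoted to the following statement. We call a
Jacobi field \emph{regular} if it extends smoothly to the conformal
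compactification.

\begin{theorem}\label{thm:reduction}
Let $(p^*,w^*)$ be a configuration with $w^*$ strictly concave. On a fixed
neighborhood of it there are real analytic functions $\Phi_t(p,w)$, defined for
small $t>0$, with the following properties.
\begin{enumerate}
\item[(a)] $\Phi_t$ is invariant under isometries of $\C$ and relabelings
  within the levels. In every $C^n$ norm,
  \begin{equation}\label{eq:expansion}
    \Phi_t=U(p,c)+\frac{V(p,c)}{4|\log t|}+O(|\log t|^{-2}).
  \end{equation}
\item[(b)] Every solution of $\nabla_p\Phi_t(p,w)=0$ determines a surface in
  $\cM(N-r+1,r)$. This assignment commutes with rotations. It is a local
  homeomorphism from the set of solutions, modulo translations of $p$, to
  $\cM(N-r+1,r)$.
\item[(c)] At a solution, the kernel of $\Hess_p\Phi_t$ modulo translations
  injects linearly into the space of regular Jacobi fields modulo translations.
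  The injection commutes with the rotations that preserve the configuration.
\end{enumerate}
\end{theorem}

Take $r$ copies of $\C$, called sheets. For each $i\in I_k$, remove a disk of
radius $\rho_i$ with center $p_i^-$ from sheet $k$, and one with center $p_i^+$
from sheet $k+1$. Let $\Omega_k$ be what remains of sheet $k$. We glue
$p_i^-+\rho_i\zeta$ to $p_i^++\rho_ie^{\ii\theta_i}/\bar\zeta$ for $|\zeta|=1$.
With the coordinate $z$ on odd sheets and $\bar z$ on even sheets, this gives a
Riemann surface $\Sigma$ of genus $N-r+1$ that depends on
$\xi=(p^\pm,\rho,\theta)$. Adding points $\infty_1,\dots,\infty_r$ gives a
compact surface $\bar\Sigma$.

Let $\ell(z)=\re(az)$ with $a\in\C$, and let $Q_1+\dots+Q_r=0$. Up to a
constant, there is a unique harmonic function $u$ on $\Sigma$ with an expansion
\[
  u=\ell(z)+Q_k\log|z|+h_k+\re(b_k/z)+O(|z|^{-2})\qquad\text{at each }\infty_k .
\]
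We define its energy as
\begin{equation}\label{eq:energy}
  E(u)=-2\pi\sum_k\big(Q_kh_k+\re(ab_k)\big).
\end{equation}
To justify the name, fix a smooth function $f$ that vanishes on a large disk
containing the holes of each sheet, and equals $\ell+Q_k\log|z|$ near
$\infty_k$. Then $v=u-f$ minimizes
\begin{equation}\label{eq:dirichlet}
  \int|\nabla v|^2-2\int v\,\Delta f
\end{equation}
over $H^1(\bar\Sigma)$. The minimum is $\int f\Delta f-\int u\Delta f$, which by
Green's formula equals $\int f\Delta f+E(u)$. The first term does not depend
on $\xi$.

Let $X=(X_1,X_2,X_3)$ be the harmonic map whose components have the data
\[
  (\ell,Q_k)=(\re z,0),\qquad(\operatorname{Im}z,0),\qquad
  \big(0,\,t(w_{k-1}-w_k)\big),
\]
and let $E$ be the sum of the three energies. We substitute
\begin{equation}\label{eq:scaling}
  \sigma=|\log t|^{-1/2},\qquad \epsilon=t/\sigma,\qquad \rho_i=t\tau_i,\qquad
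  p_i^\pm=p_i\pm\tfrac12\epsilon d_i,
\end{equation}
where $d\in\cZ\otimes\C$. The restriction on $d$ can always be achieved by
translating the sheets separately.

\begin{proposition}\label{prop:Psi}
We have $E=4\pi t^2(\Psi-\sigma^{-2}|c|^2)$, where
$\Psi(\epsilon,\sigma;\tau,\theta,d,p,w)$ is real analytic in all its arguments
near $\epsilon=\sigma=0$. At $\epsilon=0$ it is even in $\sigma$ and in
$(\theta,d)$. At $\epsilon=\sigma=0$,
\begin{equation}\label{eq:Psi0}
  \Psi=\sum_i(c_i^2\log\tau_i-2\tau_i^2\cos\theta_i)+\tfrac14|d|^2+U(p,c).
\end{equation}
If moreover $\tau=c/2$ and $d=0$, then $\partial\Psi/\partial(\sigma^2)=V/4$.
\end{proposition}

\begin{proof}
We label the holes by $\alpha$, with center $p_\alpha$ and radius
$\rho_\alpha$, and write $\bar\alpha$ for the hole glued to $\alpha$. On
$\Omega_k$,
\begin{equation}\label{eq:decomp}
  u=h_k+\ell(z)+\sum_{\alpha\text{ in sheet }k}\Big(q_\alpha\log|z-p_\alpha|
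  +\psi_\alpha\Big(\frac{z-p_\alpha}{\rho_\alpha}\Big)\Big),
\end{equation}
where $\psi_\alpha$ is harmonic outside the unit disk and vanishes at infinity.
Let $R_\alpha$ be the right hand side without $h_k$ and without the two terms
that belong to $\alpha$. It is harmonic on a disk of fixed size about
$p_\alpha$. Comparing Fourier series on the necks, we see that $u$ is harmonic
on $\Sigma$ if and only if $q_{\bar\alpha}=-q_\alpha$,
\begin{equation}\label{eq:match}
  \psi_{\bar\alpha}(\zeta)
  =R_\alpha(p_\alpha+\rho_\alpha e^{\pm\ii\theta_\alpha}/\bar\zeta)-R_\alpha(p_\alpha),
\end{equation}
and the mean values of $u$ on the circles $\alpha$ and $\bar\alpha$ agree. The
sign in \eqref{eq:match} is $+$ if $\alpha$ is the lower hole. Write $q_i$ for
the coefficient at $p_i^+$. The sums of $q$ over the levels are determined by
the $Q_k$.

For given $a$ and $q$, \eqref{eq:match} is a linear system for the
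$\psi_\alpha$. In the supremum norm it is analytic in $(p^\pm,\tau,\theta,t)$,
also at $t=0$. The $\psi_\alpha$ enter the right hand side through an operator
of norm $O(t^2)$. The Neumann series gives
\begin{equation}\label{eq:psi}
  \psi_{\bar\alpha}(\zeta)=\re(\rho_\alpha\bar ae^{\mp\ii\theta_\alpha}/\zeta)
  +O(t|q|+t^3|a|).
\end{equation}
Here and below, the error terms are the indicated powers of $t$ times linear or
bilinear expressions in $a$ and $q$ with analytic coefficients.

Introduce
\begin{align*}
  K(q)&=\sum_iq_i^2\log\tau_i
   +\sum_{\{\alpha,\alpha'\}}q_\alpha q_{\alpha'}\log|p_\alpha-p_{\alpha'}|,\\
  G(q)&=|q|^2\log t+K(q)+\sum_iq_i\,\ell(p_i^+-p_i^-),
\end{align*}
where $\{\alpha,\alpha'\}$ runs over pairs of distinct holes in a common sheet.
For $\epsilon=0$ this sum is $U(p,q)$. Let $\mu_\alpha$ be the mean value of
$u-h_k$ on the circle $\alpha$. The mean value condition says that the jump of
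$\mu$ across a neck is constant on each level. Explicitly,
\begin{equation}\label{eq:flux}
  \Pi\nabla G(q)=O\big(t^2(|a|+|q|)\big).
\end{equation}
The same condition gives $\sum Q_kh_k=-\sum q_\alpha\mu_\alpha$. We read off
$b_k$ from \eqref{eq:decomp} and \eqref{eq:psi}, and obtain
\begin{equation}\label{eq:Eu}
  \frac{E(u)}{4\pi}=G(q)-|a|^2\sum_i\rho_i^2\cos\theta_i
  +O(t^2|q|^2+t^2|q||a|+t^4|a|^2).
\end{equation}

For $X_3$ we write $q=t(c+\sigma^2y)$ with $y\in\cZ$. Then \eqref{eq:flux} and
$G$ become
\[
  2y=\Pi\nabla K(c+\sigma^2y)+O(t^2),\qquad
  \frac G{t^2}+\frac{|c|^2}{\sigma^2}=K(c+\sigma^2y)-\sigma^2|y|^2 .
\]
For $X_1$ and $X_2$ we write $q=t\sigma y$ with $y\in\cZ$, and find
\[
  2y=\ell(d)+\sigma^2\Pi\nabla K(y)+O(\epsilon\sigma^2),\qquad
  \frac G{t^2}=\langle y,\ell(d)\rangle-|y|^2+\sigma^2K(y).
\]
Now put $t=\epsilon\sigma$ and regard $\epsilon$ and $\sigma$ as independent.
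In both cases the linear equation for $y$ has a unique solution, analytic near
$\epsilon=\sigma=0$. The error in \eqref{eq:Eu}, divided by $t^2$, is analytic
and vanishes at $\epsilon=0$. This proves analyticity, the parities, and
\eqref{eq:Psi0}.

At $\epsilon=0$ and $d=0$, the horizontal $y$ vanish, and $X_3$ contributes
\[
  K(c)+\tfrac14\sigma^2|\Pi\nabla K(c)|^2+O(\sigma^4).
\]
If $\tau=c/2$, then $c_i\log\tau_i$ is constant on each level, so
$|\Pi\nabla K(c)|^2=V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}(a)]
As a function of $(\tau,\theta,d)$, \eqref{eq:Psi0} has a non-degenerate
critical point at $(c/2,0,0)$. So $\Psi$ has a unique critical point nearby,
analytic in the other variables. By the parities,
\begin{equation}\label{eq:necks}
  \tau=c/2+O(\sigma^2+|\epsilon|),\qquad \theta=O(\epsilon),\qquad d=O(\epsilon).
\end{equation}
Let $\Phi_t$ be the critical value minus $\sum c_i^2(\log(c_i/2)-1/2)$, with
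$\epsilon$ and $\sigma$ given by \eqref{eq:scaling}. Then
$\Phi_t=U+\sigma^2V/4+O(\sigma^4+\epsilon)$, and $\epsilon=o(\sigma^4)$.
Invariance follows from that of $E$ and from the uniqueness of the critical
point.
\end{proof}

\section{From Critical Points to Embedded Surfaces}\label{sec:surfaces}

Let $\cR$ be the moduli space of compact Riemann surfaces of genus $g$ with $r$
marked points and a non-zero tangent vector at each of them. These data have no
automorphisms, and $\cR$ is a complex manifold of dimension $3g-3+2r$. Its
cotangent space consists of the quadratic differentials $\varphi$ that are
holomorphic except for at most double poles at the marked points. They pair
with Beltrami differentials by integration.

A surface in $\cM(g,r)$ determines a point of $\cR$. We order the ends by
height, and orient the surface so that the vertical projection preserves
orientation on the lowest end. At each end, $x_1+\ii x_2$ or its conjugate,
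alternately, equals $1/\zeta+O(1)$ in a holomorphic coordinate $\zeta$, and we
mark $\partial/\partial\zeta$. This point of $\cR$ and the logarithmic growths
$Q_k$ of the ends determine the harmonic coordinate functions up to constants,
hence the Weierstrass data. We topologize $\cM(g,r)$ as a subset of
$\cR\times\{Q\in\R^r:\sum Q_k=0\}$.

The glued surfaces define points of $\cR$ as well, through $\zeta=1/z$ or
$1/\bar z$. Translating a sheet does not change this point.

\begin{proposition}\label{prop:chart}
For fixed small $t$, the variables $(\tau,\theta,d,p)$, with $p$ taken modulo
translations, are local coordinates on $\cR$.
\end{proposition}

\begin{proof}
There are $6N-2r=2(3g-3+2r)$ real variables. So it suffices to show that a
cotangent vector $\varphi$ that annihilates all variations of $\xi$ is zero.

Near the hole $\alpha$, let $v$ be the holomorphic coordinate $z-p_\alpha$ or
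its conjugate. The gluing has the form $vv'=\gamma$ with
$|\gamma|=\rho_\alpha^2$. Write $\varphi=(P_\alpha+S_\alpha)\,dv^2$, where
$P_\alpha$ contains the negative powers of $v$ and $S_\alpha$ the others. By
Stokes' theorem, the variations of $p_\alpha$ pair with the coefficient of
$v^{-1}$. Those of $\rho_\alpha$ and $\theta_\alpha$ pair with the real and
imaginary parts of the coefficient of $v^{-2}$, which is the same on both sides
of the neck. Hence these coefficients vanish. The gluing exchanges the
exponents $n$ and $-n-4$, so the coefficient of $v^{-3}$ vanishes too, and
\[
  P_\alpha(v)=\gamma^2v^{-4}S_{\bar\alpha}(\gamma/v).
\]
On each sheet the coefficient of $\varphi$ tends to zero at infinity. So
$S_\alpha$ is the sum of the $P_{\alpha'}$ over the other holes of that sheet.
Taking suprema over small disks of fixed radius gives
$\max\|S_\alpha\|\le Ct^4\max\|S_\alpha\|$. Therefore $\varphi=0$.
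\end{proof}

\begin{proposition}\label{prop:embedded}
If \eqref{eq:necks} holds and $t$ is small, then $X$ is a proper embedding. The
bound on $t$ is uniform for $(p,w)$ near $(p^*,w^*)$.
\end{proposition}

\begin{proof}
By \eqref{eq:necks}, the horizontal components have $q=O(t^2)$, and their
constants $h_k$ differ by $O(t^2|\log t|)$. After a translation,
\eqref{eq:decomp} and \eqref{eq:psi} give on $\Omega_k$
\begin{align}
  X_1+\ii X_2&=z+\sum_\alpha\frac{\rho_\alpha^2}{\bar z-\bar p_\alpha}+o(t),
  \label{eq:horizontal}\\
  X_3&=h_k+\sum_\alpha q_\alpha\log|z-p_\alpha|+O(t^2).\label{eq:vertical}
\end{align}
The error in \eqref{eq:horizontal} has gradient $o(1)$. From now on $h_k$,
$q_i$ and $Q_k$ refer to $X_3$. For $i\in I_k$ we have $q_i=tc_i+O(t/|\log t|)$
and $h_{k+1}-h_k=2tc_i|\log t|+O(t)$.

In the coordinate $\zeta=(z-p_i^-)/\rho_i$, a translate of $X/t$ converges
smoothly on compact subsets of $\C^*$ to the embedded catenoid
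\[
  \big(\tfrac12c_i(\zeta+1/\bar\zeta),\,-c_i\log|\zeta|\big).
\]
At distance much larger than $t$ from the holes, the differential of
$X_1+\ii X_2$ is close to the identity. So $X$ is a proper immersion.

Suppose that, along a sequence $t\to0$, distinct points $z\in\Omega_k$ and
$z'\in\Omega_l$ with $k\le l$ have the same image. Then $|z-z'|=O(t)$, and the
two local descriptions just given exclude $k=l$. Put
\[
  H_k(z)=\tfrac12(h_k+h_{k+1})+\tfrac12(Q_k+Q_{k+1})\log(1+|z|),
\]
and let $\delta_k(z)$ be the minimum of $1$ and the distances $|z-p_i|$ for
$i\in I_k$. Strict concavity means that $Q_1<\dots<Q_r$. So
\eqref{eq:vertical} shows that $(H_k-X_3)/t$ on $\Omega_k$ and $(X_3-H_k)/t$ on
$\Omega_{k+1}$ are both at least
\[
  \frac{w_k}{n_k}\log\frac{\delta_k}{t}-C,
\]
which is bounded below. Moreover $(H_{k+1}-H_k)/t\to\infty$ uniformly. Hence
$X_3(z)=X_3(z')$ forces $l=k+1$ and $\delta_k(z),\delta_k(z')=O(t)$. Both
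points then stay in a compact part of one rescaled neck, where $X$ is
injective. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}(b)]
The Hopf differential $\varphi=(\partial X_1)^2+(\partial X_2)^2+(\partial
X_3)^2$ is holomorphic, and its coefficient is $O(|z|^{-2})$ on each sheet. So
it is a cotangent vector of $\cR$. Identify nearby glued surfaces by
diffeomorphisms that are the identity on the support of $f$. Since $u-f$
minimizes \eqref{eq:dirichlet}, only the change of conformal structure
contributes to the derivative of $E$. The usual first variation formula for the
Dirichlet integral gives
\begin{equation}\label{eq:first}
  dE(\dot\xi)=C\re\int\varphi\,\mu(\dot\xi),
\end{equation}
where $C\ne0$ is a constant and $\mu(\dot\xi)$ is the Beltrami differential of
the variation. By Proposition~\ref{prop:chart}, $X$ is conformal exactly at the
critical points of $\Psi$ in $(\tau,\theta,d,p)$. For $(\tau,\theta,d)$ near
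$(c/2,0,0)$, these correspond to the critical points of $\Phi_t$ in $p$.

At such a point, $X$ is a complete minimal embedding by
Proposition~\ref{prop:embedded}. Its total curvature is finite because
$\partial X$ is meromorphic on $\bar\Sigma$. Conversely, by
Proposition~\ref{prop:chart}, every nearby element of $\cM(g,r)$ is the
harmonic map of a unique nearby value of $(\tau,\theta,d,p,w)$, with $p$ modulo
translations. This map is conformal, so the value is critical.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}(c)]
A vector in the kernel of $\Hess_p\Phi_t$ lifts to a vector $\dot\xi$ in the
kernel of the Hessian of $E$. Differentiating \eqref{eq:first} and using
Proposition~\ref{prop:chart}, we get $\dot\varphi=0$. Along $\dot\xi$, the
harmonic maps thus stay conformal to first order, so their mean curvature
vanishes to first order. Hence the normal component of $\dot X$ is a Jacobi
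field. It is regular because $\dot X$ is bounded and harmonic near the ends. Up
to translations it does not depend on how we identify the surfaces, so the
construction commutes with rotations.

Suppose that this Jacobi field is induced by a translation. After subtracting a
constant, $\dot X=dX(Y)$ for a vector field $Y$ that vanishes to second order
at the points $\infty_k$. Since $\dot\varphi=0$, the conformal structure varies
like that of the induced metric, so $\mu(\dot\xi)=\bar\partial Y$. By Stokes'
theorem this pairs to zero with every cotangent vector of $\cR$.
Proposition~\ref{prop:chart} shows that $\dot\xi$ is a translation of $p$.
\end{proof}

\section{Degenerate Ring Configurations}\label{sec:rings}

From now on $r\ge4$, $n_1=1$ and $n_2=\dots=n_{r-1}=m$, so that
$g=(r-2)(m-1)$. We write $c_l$ for the neck size on level $l$, and put
$\kappa=1-1/m$. The neck of the first level is kept at the origin. By
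translation invariance, its balance equation follows from the others.

In a \emph{ring configuration}, the necks of level $l\ge2$ are the roots of
$z^m=u_l$, where the $u_l$ are real with alternating signs. Put
\[
  s_l=\frac{u_l}{u_l-u_{l+1}}\in(0,1)\quad(2\le l\le r-2),\qquad s_1=s_{r-1}=0 .
\]
Similar variables are used in~\cite{CCL}. For $0\le j<m$ and $p^m=u$, we have
the elementary identities
\begin{equation}\label{eq:sums}
\begin{gathered}
  \sum_{\omega^m=u}\frac{\omega^{j+1}}{z-\omega}=\frac{muz^j}{z^m-u},\qquad
  \sum_{\omega^m=u,\ \omega\ne p}\frac{\omega^{j+1}}{p-\omega}
   =\Big(j-\frac{m-1}2\Big)p^j,\\
  \sum_{\omega^m=u,\ \omega\ne p}\frac{p\,\omega\,(\omega^j-p^j)}{(p-\omega)^2}
   =\frac{j(m-j)}2\,p^j .
\end{gathered}
\end{equation}
The first is a partial fraction decomposition, and the others follow by
expanding it at $z=p$. The balance equations are $F_i=0$, where
\[
  F_i=2p_i\frac{\partial U}{\partial p_i}
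  =\sum_{i'\ne i}\chi_{ii'}c_ic_{i'}\frac{p_i}{p_i-p_{i'}} .
\]
For a ring configuration they reduce to
\begin{equation}\label{eq:balance}
  \kappa w_l=s_lw_{l+1}+(1-s_{l-1})w_{l-1},\qquad 2\le l\le r-1 .
\end{equation}
Given $w'=(w_2,\dots,w_{r-1})$, these equations determine
$s_{r-2},\dots,s_2,w_1$ in turn. Conversely, the $s_l$ and $w_{r-1}$ determine
$w$. So $w'$ is a local parameter for balanced ring configurations up to
similarity.

Now vary a balanced ring configuration in the $j$-th Fourier mode, $0\le j<m$.
This means that a point $p$ of level $l\ge2$ moves with
$\dot p/p=\delta_lp^j$. Put
\[
  \beta=j/m,\qquad B=\beta(1-\beta),\qquad T_l=s_l(1-s_l),\qquad e_l=c_lc_{l+1},
\]
with $c_r=0$. We have
\[
  \dot F_i=\sum_{i'\ne i}\chi_{ii'}c_ic_{i'}\frac{p_ip_{i'}}{(p_i-p_{i'})^2}
  \Big(\frac{\dot p_{i'}}{p_{i'}}-\frac{\dot p_i}{p_i}\Big).
\]
By \eqref{eq:sums} and the derivative of its first identity,
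$\dot F_i=m^2p_i^j(M_\beta\delta)_l$ for $i\in I_l$, where
\begin{multline}\label{eq:M}
  (M_\beta\delta)_l=(c_l^2B-e_lT_l-e_{l-1}T_{l-1})\,\delta_l\\
  +e_l(1-s_l)(s_l-\beta)\,\delta_{l+1}
  +e_{l-1}s_{l-1}(1-s_{l-1}-\beta)\,\delta_{l-1}.
\end{multline}
Since $F_i=0$, the variation of $\partial U/\partial q_i$ is
\begin{equation}\label{eq:potential}
  -\re\sum_{i'\ne i}\chi_{ii'}c_{i'}\frac{\dot p_{i'}}{p_i-p_{i'}}
  =-m\re\big(p_i^j(L_\beta\delta)_l\big),
\end{equation}
where
\[
  (L_\beta\delta)_l=c_l(2\beta-\kappa)\delta_l+c_{l+1}(1-s_l)\delta_{l+1}
  +c_{l-1}s_{l-1}\delta_{l-1}.
\]

The matrix $M_\beta$ is tridiagonal, and the products of its opposite
off-diagonal entries are $e_l^2T_l(T_l-B)$. So $\det M_\beta=P(B)$ for a
polynomial $P$ of degree $r-2$ whose coefficients depend on $w'$. The matrix
$-M_0$ is the Laplacian of a path with positive weights $e_lT_l$. Its kernel
consists of the constants, and $P(0)=0$.

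Write $B_j=j(m-j)/m^2$, and let $J$ be a non-empty set of integers in
$[2,m/2]$. We call a balanced ring configuration \emph{$J$-resonant} if the
following conditions hold.
\begin{itemize}
\item[(R1)] $w$ is strictly concave.
\item[(R2)] For $1\le j\le m/2$, we have $P(B_j)=0$ if and only if $j\in J$.
  The functions $w'\mapsto P(B_j)$, $j\in J$, have independent differentials.
\item[(R3)] For $j\in J$ and $\beta\in\{j/m,1-j/m\}$, the kernel of $M_\beta$
  is a line, and $L_\beta$ does not vanish on it.
\end{itemize}

\begin{proposition}\label{prop:many}
Let $r\ge4$. For all sufficiently large $m$ there is a $J$-resonant
configuration with $|J|=r-3$ and $m/2\notin J$.
\end{proposition}

\begin{proof}
Let $J$ consist of the numbers $j_l=r(l-1)(r-1-l)+l$ for $2\le l\le r-2$. They
are distinct modulo $r$. With $j_1=j_{r-1}=0$ they form a strictly concave
sequence.

Put $s_l=v_l/m$ with $v_l$ near $j_l$ and $v_1=v_{r-1}=0$, and normalize
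$w_{r-1}=m$. By \eqref{eq:balance}, each $w_l/m$ with $1\le l\le r-1$ is
analytic in $(v,1/m)$ and equals $1+O(1/m)$. Substituting this back gives
\[
  w_l-w_{l-1}=1+v_l-v_{l-1}+O(1/m),\qquad 2\le l\le r-1 .
\]
These differences are bounded and decreasing, while $w_1-w_0=m+O(1)$ and
$w_r-w_{r-1}=-m$. This proves (R1).

Regard $P$ as a polynomial in $B$, the $T_l$ and $c_2,\dots,c_{r-1}$. If all
these $c_l$ equal $1$, the leading principal minors satisfy
\[
  P_l=(B-T_l-T_{l-1})P_{l-1}+T_{l-1}(B-T_{l-1})P_{l-2}.
\]
By induction $P_l=(B-T_2)\cdots(B-T_l)$. Since $P$ is homogeneous in $(B,T)$,
we conclude that
\[
  m^{r-2}P(b/m)=b\prod_{l=2}^{r-2}(b-v_l)+O(1/m),
\]
coefficientwise and analytically in $(v,1/m)$. So the non-zero roots of $P$ are
simple and have the form $b_l(v)/m$, where $v\mapsto b(v)$ tends to the
identity in $C^1$. For large $m$ we can solve $b_l(v)=j_l(1-j_l/m)$ for all $l$
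at once. This proves (R2).

Let $j\in J$ and $\beta=j/m$. The subdiagonal entries of $M_\beta$ are
non-zero, so a kernel vector is determined by $\delta_{r-1}$. The last row of
\eqref{eq:M} gives $s_{r-2}\delta_{r-2}=O(1/m)\delta_{r-1}$. Hence
$(L_\beta\delta)_{r-1}=(-1+O(1/m))\delta_{r-1}$.

For $\beta=1-j/m$, the superdiagonal entries are non-zero, so a kernel vector
is determined by $\delta_2$. The first row gives $\delta_3=O(1/m)\delta_2$.
Hence $(L_\beta\delta)_2=(1+O(1/m))\delta_2$. This proves (R3).
\end{proof}

\begin{proposition}\label{prop:four}
For $r=4$ and every $m\ge5$ there is a $\{\lfloor m/2\rfloor\}$-resonant
configuration.
\end{proposition}

\begin{proof}
Take $c_2=1$ and $c_3=x$, and write $s=s_2$. From \eqref{eq:balance} and
\eqref{eq:M},
\[
  s=1-\kappa x,\qquad w_1=(m-1)(1+x^2)-mx,\qquad P(B)=x^2B\big(B-\Gamma(x)\big),
\]
where $\Gamma(x)=\kappa(1-\kappa x)(1-x+x^2)$. The quadratic polynomial
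$\Gamma'/\kappa$ has discriminant $4(1+\kappa)(1-2\kappa)<0$, so $\Gamma'<0$.
Moreover
\[
  \Gamma(1)=B_1<B_{\lfloor m/2\rfloor}\le\tfrac14<\tfrac38(1-m^{-2})=\Gamma(\tfrac12).
\]
So $\Gamma(x)=B_{\lfloor m/2\rfloor}$ has a unique solution, and it lies in
$(1/2,1)$. There $0<s<1$, and (R2) holds.

We have $2w_3>w_2$ and $w_1+w_3=(m-1)(1+x^2)<2w_2$. It remains to check that
\[
  2w_1-w_2=2(m-1)x^2-2mx+m-2
\]
is positive. For $m\ge6$ its discriminant $4(-m^2+6m-4)$ is negative. For $m=5$
it equals $(2x-1)(4x-3)$, and $x>3/4$ because $\Gamma(3/4)=13/50>B_2$. This
proves (R1).

Let $j$ be $\lfloor m/2\rfloor$ or $\lceil m/2\rceil$, and $\beta=j/m$. Adding
the two rows of $M_\beta\delta=0$ and dividing by $\beta$ gives
\[
  (1-\beta-xs)\delta_2+x^2(1-\beta-\kappa)\delta_3=0 .
\]
Together with $(L_\beta\delta)_3=s\delta_2+x(2\beta-\kappa)\delta_3=0$, this is
a linear system with determinant
\[
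  \frac xm\big((1-\beta)(2j-m+1)+xs(m-2-j)\big).
\]
Both summands are non-negative, and for $m\ge5$ they do not vanish together. So
the functional $\delta\mapsto(L_\beta\delta)_3$ is injective on the kernel of
$M_\beta$. This proves (R3).
\end{proof}

\section{Crossing the Dihedral Locus}\label{sec:crossing}

In view of Propositions~\ref{prop:many} and~\ref{prop:four},
Theorems~\ref{thm:main} and~\ref{thm:four} are special cases of the following.

\begin{theorem}\label{thm:crossing}
Let $(p^*,w^*)$ be $J$-resonant. For every small $t$ there is a surface
$\Sigma\in\cM(g,r)$, invariant under a rotation of order $m$ about a vertical
axis, that has properties (1)--(3) of Theorem~\ref{thm:main}. The dimension in
(1) is to be replaced by $2|J|$ if $m/2\notin J$, and by $2|J|-1$ otherwise.

If $J=\{m/2\}$, a neighborhood of $\Sigma$ is homeomorphic to a neighborhood of
the origin in $\{y\in\R^{r+1}:y_1y_2=0\}$.
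\end{theorem}

We first construct the symmetric surfaces. Keep the central neck at $0$ and
write the other positions as
\[
  p_i=p_i^*\exp(\lambda+\ii\vartheta+\eta_i),\qquad \lambda,\vartheta\in\R,\qquad
  \sum_{i\in I_2}\eta_i=0 .
\]
The space $\cH$ of these $\eta$ is the direct sum of the Fourier modes
\[
  \cH_j=\{\eta\in\cH:\eta_i=\delta_l\,(p_i^*)^j\text{ for }i\in I_l\},
  \qquad 0\le j<m .
\]
The dihedral group of $p^*$ acts linearly on $\cH$. The rotation shifts each
ring cyclically, and the reflection in the real axis conjugates $\delta$. Let
$\cH^\R=\bigoplus\cH_j^\R$ be the subspace fixed by this reflection. The
function $\Phi_t$ is invariant under the group and independent of $\vartheta$.

The derivative $\partial_\lambda U=\sum_{i<i'}\chi_{ii'}c_ic_{i'}$ depends only
on $w$ and vanishes at $w^*$. Its derivative in $w_1$ is $-w_2\ne0$. By
\eqref{eq:expansion} we can therefore solve $\partial_\lambda\Phi_t=0$ for
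$w_1$. Substituting the result into $\nabla_\eta\Phi_t$ leaves an equivariant
analytic equation
\begin{equation}\label{eq:R}
  R_t(\eta,\varpi)=0,\qquad \varpi=(\lambda,w')\in\R^{r-1}.
\end{equation}
Let $\varpi^*$ be the parameter of $(p^*,w^*)$.

The kernel of $M_0$ consists of the constants, which we have normalized away.
So the Hessian of $U$ is non-degenerate on $\cH_0$. Hence \eqref{eq:R} has a
unique small solution $\eta_t(\varpi)\in\cH_0$ for $\varpi$ in a fixed
neighborhood of $\varpi^*$. By uniqueness it is real. As $t\to0$ it converges
smoothly to the balanced ring configuration with parameter $\varpi$. Together
with $\vartheta$, these solutions form an $r$-dimensional family, which we call
the \emph{dihedral locus}.

Along this locus, $D_\eta R_t$ preserves $\cH_0$ and each $\cH_j+\cH_{m-j}$,
$1\le j\le m/2$. On the latter spaces it is the Hessian of $\Phi_t$, because
the invariant function $w_1$ has zero derivative in these directions. By (R2),
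only the blocks with $j\in J$ can be singular for small $t$ and $\varpi$ near
$\varpi^*$. We reduce each of them to a $2\times2$ matrix.

If $j<m/2$, the space $\cH_j\oplus\cH_{m-j}$ is a sum of copies of one
absolutely irreducible two-dimensional representation of the dihedral group. So
the Hessian on it consists of two copies of its restriction to
$W_j=\cH_j^\R\oplus\cH_{m-j}^\R$. By (R3), the kernel of $\Hess U$ on $W_j$ at
$(p^*,w^*)$ is spanned by two vectors $k^+\in\cH_j^\R$ and
$k^-\in\cH_{m-j}^\R$. We fix complements to them in these two spaces.

If $j=m/2$, put $W_j=\cH_j$. The kernel is $\C k$ with $k\in\cH_j^\R$, and we
put $k^\pm=(1\pm\ii)k$. As a complement we take the complexification of a
complement to $k$ in $\cH_j^\R$.

In both cases the Hessian of $\Phi_t$ is non-degenerate on the chosen
complement. Write its Schur complement, in the basis $k^+,k^-$, as
\begin{equation}\label{eq:schur}
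  \begin{pmatrix}a_j^+&b_j\\ b_j&a_j^-\end{pmatrix}.
\end{equation}
The entries are analytic functions of $\varpi$. The theorem rests on the
following sign information.

\begin{proposition}\label{prop:sign}
On a fixed neighborhood of $\varpi^*$, as $t\to0$, the function $b_j$ converges
in $C^1$ to a nowhere vanishing multiple of $P(B_j)$, and the functions
$|\log t|\,a_j^\pm$ converge in $C^1$ to positive functions.
\end{proposition}

\begin{proof}
At any configuration with dihedral symmetry, balanced or not, $\Hess U$ is the
real part of a rotation invariant complex bilinear form. This form pairs
$\cH_j$ only with $\cH_{m-j}$, and it is real on $\cH^\R$.

For $j<m/2$, the Hessian of $U$ therefore vanishes on each of the two summands
of $W_j$. For $j=m/2$ it has the form $S\oplus(-S)$ on
$\cH_j^\R\oplus\ii\cH_j^\R$. In both cases its Schur complement has zero
diagonal in the basis $k^\pm$. At a balanced ring configuration, the matrix of
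the pairing is $M_{j/m}$ up to invertible diagonal factors. So the off-diagonal
entry is a nowhere vanishing multiple of $\det M_{j/m}$. This proves the claim
about $b_j$.

By \eqref{eq:expansion}, the diagonal entries of \eqref{eq:schur} thus come, to
leading order, from $V/(4|\log t|)$. It follows that $|\log t|\,a_j^\pm$
converges in $C^1$. Since $k^\pm$ lies in the kernel of $\Hess U$ at
$\varpi^*$, the value of the limit there is $\frac14\Hess V(k^\pm,k^\pm)$.

By symmetry, $\Pi\nabla_qU=0$ at $p^*$. So $\Hess V(k^\pm,k^\pm)$ is twice the
squared norm of the variation of $\Pi\nabla_qU$ along $k^\pm$. On the rings
this variation is \eqref{eq:potential}, which has mean zero on each of them. By
(R3), $L_\beta\delta\ne0$. For $j<m/2$, the vector $\delta$ is real, and neither
$\re p^j$ nor $\re p^{m-j}$ vanishes identically on a ring. For $j=m/2$, the
number $p^j$ is real or purely imaginary, so $\re((1\pm\ii)p^j)\ne0$. In all
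cases the variation is non-zero. The limits are positive at $\varpi^*$, hence
near it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
For $j\in J$ define the analytic functions
\[
  D_j=\sqrt{a_j^+a_j^-}+b_j,\qquad D_j'=\sqrt{a_j^+a_j^-}-b_j .
\]
Their product is the determinant of \eqref{eq:schur}. By
Proposition~\ref{prop:sign}, $D_j$ converges in $C^1$ to a nowhere vanishing
multiple of $P(B_j)$. By (R2), for small $t$ there is a parameter $\varpi_t$
near $\varpi^*$ at which all $D_j$ vanish and have independent differentials.
We fix $t$, and let $\Sigma$ be the surface of the dihedral locus with this
parameter. It is invariant under a rotation of order $m$ by
Theorem~\ref{thm:reduction}(b). Since $a_j^\pm>0$, we have $D_j'>0$ near
$\varpi_t$, and \eqref{eq:schur} has rank one where $D_j=0$.

We begin with (1). At $\varpi_t$, the Hessian of $\Phi_t$ in $\eta$ has a
kernel in $\cH_j+\cH_{m-j}$ of dimension two if $j<m/2$, and of dimension one
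if $j=m/2$. By symmetry, these vectors lie in the kernel of $\Hess_p\Phi_t$. By
Theorem~\ref{thm:reduction}(c) and complete reducibility, $\Sigma$ carries
spaces of regular Jacobi fields of the same dimensions, on which the rotation
acts with eigenvalues $e^{\pm2\pi\ii j/m}$.

The rotation fixes each end, and multiplies a local coordinate $\zeta$ there by
$e^{\pm2\pi\ii/m}$. So the Taylor series of these fields contain only monomials
$\zeta^n\bar\zeta^{n'}$ with $n-n'\equiv\pm j$ modulo $m$. As $2\le j\le m/2$,
the fields are $O(|\zeta|^2)=O(|x|^{-2})$. On Killing fields the rotation has
only the eigenvalues $1$ and $e^{\pm2\pi\ii/m}$. This proves (1).

For (2), note that $\varpi_t$ is a limit of parameters at which exactly one
$D_j$ vanishes. Consider such a parameter, and restrict \eqref{eq:R} to
$\cH^\R$. There the kernel of $D_\eta R_t$ is a line. For $j<m/2$ this is
clear. For $j=m/2$ the reflection exchanges $k^+$ and $k^-$, so
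$a_j^+=a_j^-=-b_j$, and the kernel of \eqref{eq:schur} is spanned by the real
vector $k^++k^-$.

Solve all components of the equation but one by the implicit function theorem.
This leaves a scalar analytic equation $\phi(y,\varpi)=0$, where $y$ is the
component of $\eta-\eta_t(\varpi)$ along the kernel. It holds automatically on
the dihedral locus $y=0$. As in~\cite{CW}, and in the classical argument of
Crandall and Rabinowitz~\cite{CR}, we remove these solutions by passing to the
analytic function
\[
  \tilde\phi(y,\varpi)=\phi(y,\varpi)/y .
\]
Its value $\tilde\phi(0,\varpi)$ is a nowhere vanishing multiple of the
determinant of $D_\eta R_t$ on $\cH^\R$, hence of $D_j$. So
$\partial_\varpi\tilde\phi\ne0$, and $\tilde\phi=0$ is a hypersurface that
meets $y=0$ transversally. Its points with $y\ne0$ solve \eqref{eq:R}. They do
not lie in $\cH_0$, by the uniqueness of $\eta_t$. So they are not fixed by the
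rotation. By the local injectivity in Theorem~\ref{thm:reduction}(b), neither
are the corresponding surfaces. This proves (2).

For (3), note that $\varpi_t$ is also a limit of parameters at which no $D_j$
vanishes. There $D_\eta R_t$ is invertible on $\cH$, and $\cM(g,r)$ coincides
locally with the dihedral locus. If $\cM(g,r)$ were a topological manifold near
$\Sigma$, its dimension would therefore be $r$. By invariance of domain, the
dihedral locus would contain a neighborhood of $\Sigma$. This contradicts (2).

Finally, let $J=\{m/2\}$. Then the kernel of $D_\eta R_t$ at $\varpi_t$ is a
line in all of $\cH$, and the reduction above applies without restricting to
$\cH^\R$. By Theorem~\ref{thm:reduction}(b), a full neighborhood of $\Sigma$ is
given by $y\,\tilde\phi(y,\varpi)=0$ in the variables
$(y,\varpi,\vartheta)\in\R^{r+1}$. The functions $y$ and $\tilde\phi$ have
independent differentials, so they extend to a coordinate system.
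\end{proof}

\begin{remark}
The construction needs at least two rings. For $r=3$ we have $P(B)=c_2^2B$, and
no ring configuration is resonant. Our argument therefore does not decide
whether a surface with three ends can be degenerate.
\end{remark}

\end{document}
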